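\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Effective Burning Velocity of Curved Flames\\ in Random Planar Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a thin flame that is carried by a steady random incompressible flow in the plane and burns at a speed depending on its curvature. We prove that this model, the curvature G-equation, homogenizes almost surely: the flame has a deterministic burning velocity in every direction. The amplitude of the flow and the Markstein length are arbitrary, and the medium need only be stationary and ergodic. We require the mean drift across long segments to stay uniformly below the laminar speed. This is true of all mean zero flows with a finite range of dependence or a bounded stream function. The theorem also covers planar curvature flow with a positive ergodic forcing, where earlier results needed independence. The proof rests on a lower bound for a weighted bulk burning rate, in which both curvature and advection are controlled by counting arcs of the front.
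\end{abstract}

\section{Introduction}

A premixed flame is often much thinner than the eddies it meets. It can then be treated as an interface that drifts with the fluid and advances into the fresh mixture at a local speed. The flow lengthens the interface and accelerates the burning. Curvature also matters: a bulge of burned gas loses heat sideways and slows down, and a small kernel does not grow at all.

Engineering models summarize these effects by a turbulent burning velocity \cite{Pet,XYR}. The question of this paper is whether such a velocity exists when the flow is strong and random and curvature is taken into account. We show that it does for a wide class of steady planar flows, with no assumption on the pattern of the streamlines or on the decay of correlations.

The standard model is the curvature G-equation
\begin{equation}\label{G}
G_t+\Big(a(x)-d\,\nabla\cdot\frac{\nabla G}{|\nabla G|}\Big)_+|\nabla G|+u(x)\cdot\nabla G=0,\qquad x\in\R^2 .
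\end{equation}
Here $\{G<0\}$ is the burned region, $u$ is the prescribed velocity of the fluid, $a$ is the laminar speed, and $d>0$ is the Markstein length. The positive part prevents burned material from becoming fresh again. We also treat (\ref{G}) with the positive part removed. For $u=0$ that version is curvature flow with forcing $a$.

When $d=0$ the equation is convex and has a control formula. It was homogenized for periodic flows in \cite{CNS,XY}, and for stationary ergodic flows in \cite{NN,CS13}; see also \cite{BIN}. When $d>0$ convexity is lost, and with it the usual subadditive quantity. If the flow is faster than the flame, coercivity is lost as well. Gao, Long, Xin and Yu \cite{GLXY} proved that the burning velocity exists in the periodic cellular flow, by playing a deterministic game along its streamlines. In three dimensions it can fail to exist even for shear flows \cite{MMTXY}. We know of no published homogenization result for (\ref{G}) in a strong random flow.

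More is known when $u=0$. Periodic forcing was treated by Lions and Souganidis \cite{LS} under a coercivity condition, and by Caffarelli and Monneau \cite{CM} for every positive forcing in the plane. The random counterparts are due to Armstrong and Cardaliaguet \cite{AC} and to Feldman \cite{F}. Both assume a finite range of dependence and use concentration inequalities. Recent work on random obstacles \cite{FI} also rests on concentration. For nonconvex equations such hypotheses cannot be dropped in general, because ergodicity alone does not imply homogenization \cite{Z,FS}.

We now state our assumptions. Fix $d>0$, $M\ge1$ and $0\le\gamma<1$. The coefficients are Lipschitz and satisfy
\begin{equation}\label{coef}
1\le a\le M,\qquad |u|,\ |\nabla u|,\ |\nabla a|\le M,\qquad \nabla\cdot u=0 .
\end{equation}
Thus $u=\nabla^\perp\psi$, and the flux through an arc is the increment of $\psi$ between its ends. We assume that
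\begin{equation}\label{flux}
|\psi(x)-\psi(y)|\le M+\gamma|x-y|\qquad\hbox{for all }x,y .
\end{equation}
Since $M$ is arbitrary, this does not limit the amplitude of the flow. It excludes only winds that keep up with the flame over arbitrarily long stretches. Examples are given in Section \ref{examples}.

Let $\Omega$ be the set of all pairs $\omega=(a,u)$ that satisfy (\ref{coef}) and (\ref{flux}). It is compact for locally uniform convergence. Let $\mathbb P$ be a Borel probability measure on $\Omega$ that is invariant and ergodic under the translations $\tau_z\omega=\omega(\cdot+z)$. To look at large scales, let $G^\eps$ solve (\ref{G}) with $a(x),u(x),d$ replaced by $a(x/\eps),u(x/\eps),\eps d$, and with $G^\eps(\cdot,0)=g$.

\begin{thm}\label{main}
There is a deterministic continuous function $\bar H:\R^2\to\R$, positively homogeneous of degree one and positive away from the origin, with the following property. Almost surely, for every bounded uniformly continuous $g$, the solutions $G^\eps$ converge as $\eps\to0$, locally uniformly in $\R^2\times[0,\infty)$, to the viscosity solution of
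\begin{equation}\label{eff}
\bar G_t+\bar H(\nabla\bar G)=0,\qquad \bar G(\cdot,0)=g .
\end{equation}
In particular, the solution of (\ref{G}) with $G(x,0)=p\cdot x$ satisfies $G(x,t)/t\to-\bar H(p)$ as $t\to\infty$. The same holds, with its own $\bar H$, when the positive part in (\ref{G}) is removed.
\end{thm}

The case $u=0$ removes the finite range assumption from the homogenization statement of \cite{F}, although it gives no rate of convergence.

Our starting point is the bulk burning rate of Constantin, Kiselev, Oberman and Ryzhik \cite{CKOR}. For reaction-diffusion fronts they proposed to follow the total amount of burned material instead of the position of the front. Incompressibility reduces the advection in this balance to fluxes, and the rate can then be bounded from below without knowing the shape of the burning region. We apply the idea to the arrival time $m$ of the flame, for which $G=m(x)-t$ and
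\begin{equation}\label{S}
\Big(a(x)-d\,\nabla\cdot\frac{\nabla m}{|\nabla m|}\Big)_+|\nabla m|+u(x)\cdot\nabla m=1 .
\end{equation}
A subsolution of (\ref{S}) describes a front that moves at least as fast as the law prescribes. The following deterministic bound takes the place of coercivity.

\begin{thm}\label{lower}
There is a constant $L=L(M,d,\gamma)\ge1$ such that the following holds for every $\omega\in\Omega$. Let $v$ be a subsolution of (\ref{S}) in $\R^2$, with or without the positive part. If $v<\lambda$ on a compact connected set $K$ of diameter at least $2\pi d$, then
\[
v(x)\le\lambda+L\,(1+\dist(x,K))\qquad\hbox{for all }x\in\R^2 .
\]
\end{thm}

Thus any connected burned set that is long compared to $d$ spreads at a definite speed in all directions. Area growth was used for $d=0$ in \cite{CNS,CS13,BIN}. The use of planar connectedness to obtain large scale Lipschitz bounds comes from \cite{CM,F}, where $u=0$.

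Theorem \ref{lower} is proved in Section \ref{univ}. In Section \ref{arrival} we deduce that arrival times have a finite domain of dependence, up to a small loss. In Section \ref{flat} we define the slowest and the fastest asymptotic speeds of a flat front. Section \ref{exist} shows that they agree, by applying the subadditive ergodic theorem to slopes close to a given one. Section \ref{general} completes the proof of Theorem \ref{main}.

We do not treat time dependent flows, nor ergodic flows that violate (\ref{flux}). In what follows $B_r(z)$ is an open disc, $B_r=B_r(0)$, and $e$ always denotes a unit vector.

\section{Preliminaries and an upper bound on the burning speed}

Write the spatial operator in (\ref{G}) and (\ref{S}) as $F(\nabla^2G,\nabla G,x)$. With or without the positive part, we have for $p\ne0$
\begin{equation}\label{Fb}
|p|-d\,\frac{p^\perp\cdot Xp^\perp}{|p|^2}+u(x)\cdot p\ \le\ F(X,p,x)\ \le\ 2M|p|+d\|X\| .
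\end{equation}
All arguments below apply to both versions. Equations are understood in the viscosity sense, with the semicontinuous envelopes of $F$ at $p=0$. Subsolutions are upper semicontinuous, supersolutions are lower semicontinuous, and both are real valued. We write $m_*$ for the lower semicontinuous envelope of $m$.

The operator $F$ is degenerate elliptic and geometric, and $|F(X,p,x)-F(X,p,y)|\le2M|x-y||p|$. We use the following standard facts \cite{CIL,Giga,GGIS}; see also \cite[Section 2]{GLXY}.
\begin{itemize}
\item[(V1)] A continuous nondecreasing function of a subsolution of (\ref{G}) is a subsolution. The same holds for supersolutions.
\item[(V2)] Let $G_1$ be a subsolution and $G_2$ a supersolution of (\ref{G}), semicontinuous up to $t=0$. If $G_1(\cdot,0)\le g\le G_2(\cdot,0)$ for a uniformly continuous $g$, then $G_1\le G_2$. (Unbounded functions are reduced to bounded ones by composing with $\arctan$.) Uniformly continuous data give a unique continuous solution.
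\item[(V3)] Subsolutions and supersolutions are stable under upper and lower half-relaxed limits respectively, when the coefficients converge locally uniformly. The upper envelope of a locally bounded supremum of subsolutions is a subsolution.
\end{itemize}
Properties (V1) and (V2) also hold for (\ref{eff}).

From now on the words subsolution and supersolution refer to (\ref{S}) unless another equation is named. If $v$ is a subsolution, then $v-t$ is a subsolution of (\ref{G}), and likewise for supersolutions. Constants are subsolutions. If $v$ is a subsolution and $\theta$ is smooth with $0<\theta'\le1$, then $\theta(v)$ is a subsolution. By approximation, so are $\min(v,c)$ and $\max(v,c)$.

Finally, the second inequality in (\ref{Fb}) shows that
\begin{equation}\label{cone}
-c_0\sqrt{1+|x-x_0|^2}\quad\hbox{is a subsolution for}\quad c_0=(2M+d)^{-1}.
\end{equation}
This will bound the speed of the flame by $1/c_0$.

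\section{A universal lower bound for the weighted burning rate}\label{univ}

We now prove Theorem \ref{lower}. The total burning rate in the plane may be infinite, so we localize it with a weight. Set
\[
\beta=\frac{1-\gamma}{4},\qquad R=\frac{2\pi d+M}{\beta},\qquad \chi(x)=e^{-|x|/R}.
\]
The first lemma says that inside a disc each arc of the front loses only a fixed amount to curvature and to the fluctuations of the flow, however long the arc is.

\begin{lemma}\label{arcs}
Let $E$ be a connected open set with smooth boundary that contains the origin and has diameter at least $2\pi d$. Let $n$ be its outer normal and $\kappa=\nabla\cdot n$. Suppose that $\partial B_r$ meets $\partial E$ transversally in $N(r)\ge0$ points, and let $\ell(r)$ be the length of $\partial E\cap B_r$. Then
\begin{equation}\label{arcineq}
\int_{\partial E\cap B_r}(1-\beta-d\kappa+u\cdot n)\,ds\ \ge\ \beta\,\ell(r)-\Big(\pi d+\frac M2\Big)N(r).
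\end{equation}
\end{lemma}
{\bf Proof.} Suppose first that $E\subset B_r$. The flux through $\partial E$ is zero. By the Gauss--Bonnet formula the total curvature is $2\pi$ times the Euler characteristic of $E$, so it is at most $2\pi$. Since $\ell\ge4\pi d$, the integral is at least $(1/2-\beta)\ell\ge\beta\ell$.

Now let $E\not\subset B_r$. The set $\partial E\cap B_r$ consists of closed curves and of $N/2$ arcs. The closed curves carry no flux, so (\ref{flux}) gives
\[
\int_{\partial E\cap B_r}u\cdot n\,ds\ge-\gamma\ell-\frac{MN}{2}.
\]
It remains to show that the total curvature is at most $\pi N$. Since $E$ is connected, every component of $E\cap B_r$ has a component of $E\cap\partial B_r$ on its boundary. If $N>0$, there are therefore at most $N/2$ components, each of Euler characteristic at most one. In the Gauss--Bonnet formula for $E\cap B_r$, the circular arcs and the corners contribute positive amounts. Hence $\int_{\partial E\cap B_r}\kappa\,ds\le2\pi\cdot N/2$. If $N=0$, then $\partial B_r\subset E$. There is then one component, the circle contributes $2\pi$, and $\int_{\partial E\cap B_r}\kappa\,ds\le0$. $\Box$

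\medskip
To apply this we need smooth fronts. The price is an error that is small after integration.

\begin{lemma}\label{smooth}
Let $v$ be a bounded subsolution in $\R^2$ that is negative on a compact set $K$. There are a smooth function $\phi$ with bounded gradient and a Borel function $\zeta\ge0$ such that $\phi<0$ on $K$, $v\le\phi+1$, $\int\chi\zeta\,dx\le1$, and
\begin{equation}\label{approx}
\Big(1-\beta-d\,\nabla\cdot\frac{\nabla\phi}{|\nabla\phi|}\Big)|\nabla\phi|+u\cdot\nabla\phi\le1+\zeta\qquad\hbox{where }\nabla\phi\ne0 .
\end{equation}
\end{lemma}
{\bf Proof.} Let $v^\delta(x)=\max_y[v(y)-|x-y|^2/2\delta]$. This function is Lipschitz, $v^\delta\ge v$, and $\nabla^2v^\delta\ge-I/\delta$. Fix $\delta$ so small that $v^\delta<0$ on $K$ and every maximizer $y$ satisfies $M|x-y|\le\beta$. If $v^\delta$ is twice differentiable at $x$, then $(\nabla v^\delta(x),\nabla^2v^\delta(x))$ is a superjet of $v$ at $y$. By (\ref{Fb}) and the Lipschitz bound on $u$, the function $v^\delta$ satisfies (\ref{approx}) with $\zeta=0$ at almost every point where $\nabla v^\delta\neq0$.

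Let $\phi_k$ be standard mollifications of $v^\delta$. They converge to $v^\delta$ uniformly. Their first and second derivatives converge almost everywhere, and $\nabla^2v^\delta=0$ almost everywhere on $\{\nabla v^\delta=0\}$; see \cite[Chapter 6]{EG}. Let $\zeta_k$ be the least nonnegative function for which $\phi_k$ satisfies (\ref{approx}). Then $\zeta_k\to0$ almost everywhere. The $\zeta_k$ are uniformly bounded, since $\nabla\phi_k$ is uniformly bounded and $\nabla^2\phi_k\ge-I/\delta$. Thus $\int\chi\zeta_k\,dx\to0$, and we take $\phi=\phi_k$ with $k$ large. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{lower}.} Let $R_1=\pi d+2$. We will find $T=T(M,d,\gamma)\ge1$ such that, if $\lambda=0$ and $0\in K$, then
\begin{equation}\label{step}
v<T\qquad\hbox{in }B_{R_1}.
\end{equation}
The disc $B_{R_1}$ contains the closed disc of radius $\pi d$ about any point of $\bar B_1$, and such a disc can serve as a new $K$. Since $\Omega$ is invariant under translations, iteration of (\ref{step}) gives the theorem with $L=T$.

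To prove (\ref{step}) we may replace $v$ by $\max(-1,\min(v,T))$. Take $\phi$ and $\zeta$ from Lemma \ref{smooth}. For regular values $t$ of $\phi$ define the weighted bulk burning rate
\[
V(t)=\int_{\{\phi=t\}}\chi\,\frac{1+\zeta}{|\nabla\phi|}\,ds .
\]
Apart from the error $\zeta$, this is the rate of growth of $\int_{\{\phi<t\}}\chi\,dx$. By the coarea formula,
\begin{equation}\label{fuel}
\int_0^\infty V(t)\,dt\le\int\chi(1+\zeta)\,dx\le2\pi R^2+1 .
\end{equation}

Let $t>0$ be a regular value with $V(t)<\infty$. Let $E_t$ be the component of $\{\phi<t\}$ that contains $K$, and set $P(t)=\int_{\partial E_t}\chi\,ds$. This is finite because $\nabla\phi$ is bounded. We claim that
\begin{equation}\label{bulk}
V(t)\ge\frac\beta2\,P(t).
\end{equation}
By Sard's theorem, Lemma \ref{arcs} applies to $E_t$ for almost every $r$. Together with (\ref{approx}) it gives
\[
\int_{\{\phi=t\}\cap B_r}\frac{1+\zeta}{|\nabla\phi|}\,ds\ge\beta\,\ell(r)-\frac{\beta R}{2}N(r).
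\]
Multiply by $R^{-1}e^{-r/R}$ and integrate over $r>0$. The left side becomes $V(t)$, and $\ell$ becomes $P(t)$. The coarea formula for the function $|x|$ on the curve $\partial E_t$ gives $\int_0^\infty N(r)e^{-r/R}dr\le P(t)$. This proves (\ref{bulk}).

Put $\ell_0=\min(1,d/2M)$. By (\ref{fuel}) and (\ref{bulk}), there is $T_1=T_1(M,d,\gamma)$ and a regular value $t\in(0,T_1)$ for which the length of $\partial E_t\cap B_{R_1+1}$ is less than $\ell_0$. Every component of $\partial E_t$ that meets $B_{R_1}$ is then a Jordan curve of length less than $\ell_0$. The set $E_t$ is connected and has diameter greater than $\ell_0$, so it lies outside each of these curves.

Let $x\in B_{R_1}$. If $x\in\bar E_t$, then $v(x)\le t+1$. Otherwise follow the segment from $x$ to the origin until it first meets $\bar E_t$. It arrives at one of the Jordan curves $\Gamma$, and it arrives from the inside. Hence $x$ lies in the domain $D$ enclosed by $\Gamma$. Choose $x_1\in\Gamma$ and set
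\[
\Phi(y)=t+1+\frac2d\big(\ell_0^2-|y-x_1|^2\big).
\]
We have $v\le\Phi$ on $\Gamma$. In $D$ we have $\nabla\Phi\ne0$, and (\ref{Fb}) gives $F(\nabla^2\Phi,\nabla\Phi,y)\ge4-4M\ell_0/d\ge2$. So $v-\Phi$ has no maximum in $D$, and $v(x)\le\Phi(x)\le t+2$. This proves (\ref{step}) with $T=T_1+2$. $\Box$

\section{Arrival times and their domain of dependence}\label{arrival}

Let $S$ be a nonempty open set all of whose components have diameter greater than $2\pi d$. Define the arrival time from $S$ by
\[
m_S(x)=\sup\{v(x):\ v\hbox{ is a subsolution in }\R^2,\ v\le0\hbox{ on }S\}.
\]
Maximal subsolutions are a standard tool in stochastic homogenization; see \cite{AC}. We call a function $v$ {\it coarsely Lipschitz} if
\[
|v(x)-v(y)|\le L(1+|x-y|)\qquad\hbox{for all }x,y\in\R^2 .
\]
Then $v_*$ is also coarsely Lipschitz, and $v-L\le v_*\le v$. If $v_n$ are coarsely Lipschitz, $R_n\to\infty$ and $v_n(0)/R_n$ is bounded, then a subsequence of $v_n(R_nx)/R_n$ converges locally uniformly to a Lipschitz function.

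\begin{lemma}\label{mS}
The function $m_S$ is a nonnegative, coarsely Lipschitz subsolution in $\R^2$ that vanishes on $S$. Its envelope $(m_S)_*$ is a supersolution outside $\bar S$, and
\begin{equation}\label{growth}
c_0(\dist(x,S)-1)\le m_S(x)\le L(1+\dist(x,S)).
\end{equation}
For each $x$, the map $\omega\mapsto m_S(x)$ is upper semicontinuous.
\end{lemma}
{\bf Proof.} Zero is a competitor, so $m_S\ge0$. The lower bound in (\ref{growth}) follows from (\ref{cone}). The upper bound follows from Theorem \ref{lower}, applied to paths in $S$. Since $S$ is open, the upper envelope of $m_S$ is a competitor, and so it equals $m_S$. For the same reason (V3) gives the semicontinuity in $\omega$. The supersolution property is the usual bump step of Perron's method \cite{CIL,Giga}.

We claim that for $\lambda>0$ every component $U$ of the open set $\{m_S<\lambda\}$ meets $S$. Otherwise, let $v=\lambda$ in $U$ and $v=m_S$ elsewhere. Since $m_S\ge\lambda$ on $\partial U$, the function $v$ is upper semicontinuous. It is constant in $U$. At a point outside $U$, any test function that touches $v$ from above also touches $m_S$ from above. So $v$ is a competitor that exceeds $m_S$ in $U$, which is absurd.

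Thus $U$ contains a component of $S$. Hence, for every $x$ and every $\lambda>m_S(x)$, there is a path through $x$ of diameter at least $2\pi d$ on which $m_S<\lambda$. Theorem \ref{lower} now gives $m_S(y)\le m_S(x)+L(1+|x-y|)$. $\Box$

\medskip
Curvature transmits information at infinite speed, so there is no exact domain of dependence. The next lemma is a substitute. Quantitative estimates of this kind were obtained for $u=0$ in \cite{AC,F}. We need no rate, and can argue by compactness. For $z\in\R^2$ and $r,\Lambda>0$ let
\[
O(z,e,r,\Lambda)=\{x\in B_{\Lambda r}(z):\ (x-z)\cdot e>-r\}.
\]
The {\it base} of this set is the part of its boundary on which $(x-z)\cdot e=-r$.

\begin{lemma}\label{dod}
For each $\eta\in(0,1)$ there is $\Lambda\ge2$ with the following property. Let $\omega\in\Omega$, $r\ge\Lambda$ and $O=O(z,e,r,\Lambda)$. Let $v$ and $w$ be coarsely Lipschitz, with $v$ a subsolution and $w$ a supersolution in $O$. If $v\le0$ on the base of $O$ and $w\ge0$ in $\bar O$, then
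\[
v(z)\le w(z)+\eta r .
\]
\end{lemma}
{\bf Proof.} Suppose that for each $\Lambda=n\ge2$ there is a counterexample $\omega_n,r_n,O_n,v_n,w_n$. We may take $z=0$. Since $v_n(0)\le2Lr_n$, we may also replace $v_n$ by $\min(v_n,2Lr_n)$. Put $\delta=\eta/4L$ and
\[
\Theta_n=(1-\delta)v_n-w_n-\frac{2L}{n}|x| .
\]
Then $\Theta_n(0)\ge\eta r_n/2$. Also $\Theta_n\le0$ on the base of $O_n$ and on the circular part of $\partial O_n$. Let $y_n$ be a maximum point of $\Theta_n$ in $\bar O_n$. The coarse Lipschitz bounds imply that $\dist(y_n,\partial O_n)\to\infty$.

Translate $y_n$ to the origin and subtract constants so that $v_n(0)=w_n(0)=0$. On discs that exhaust the plane we then have
\[
(1-\delta)v_n\le w_n+\frac{2L}{n}|x| .
\]
The functions $g_n(x)=\inf_y[w_n(y)+L|x-y|]$ are $L$-Lipschitz and satisfy $w_n-L\le g_n\le w_n$. Along a subsequence, $g_n\to g$ locally uniformly and the translated coefficients converge in $\Omega$. Let $v$ be the upper half-relaxed limit of $v_n$, and $w$ the lower half-relaxed limit of $w_n$. They are a subsolution and a supersolution in $\R^2$ for the limiting coefficients, and
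\[
(1-\delta)v-L\le g\le w .
\]
By (V1) and (V2), $(1-\delta)(v-t)-L\le w-t$ for all $t>0$. This fails when $t$ is large. $\Box$

\section{Flat fronts in a random flow}\label{flat}

Let $m_{e,\sigma}$ be the arrival time from the half-plane $\{x\cdot e<\sigma\}$. Maximality and (\ref{growth}) give
\begin{equation}\label{shift}
m_{e,\sigma}(x,\tau_z\omega)=m_{e,\sigma+z\cdot e}(x+z,\omega),\qquad
|m_{e,\sigma}-m_{e,\sigma'}|\le L(1+|\sigma-\sigma'|).
\end{equation}
We first define the largest and the smallest asymptotic slowness of a flat front. The passage from the origin to other points follows a standard argument; see \cite{KRV}.

\begin{lemma}\label{rho}
There are deterministic continuous functions $\rho^\pm$ on the unit circle, with $c_0\le\rho^-\le\rho^+\le L$, that have the following properties.
\begin{itemize}
\item[(i)] If $b\cdot e=1$, then almost surely
\[
\liminf_{s\to\infty}\frac{m_{e,0}(sb)}{s}=\rho^-(e),\qquad
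\limsup_{s\to\infty}\frac{m_{e,0}(sb)}{s}=\rho^+(e).
\]
\item[(ii)] There is a translation invariant set $\Omega_0$ of full probability on which, for every $e$,
\begin{equation}\label{unif}
\rho^-(e)(x\cdot e-\sigma)-o(R)\le m_{e,\sigma}(x)\le\rho^+(e)(x\cdot e-\sigma)+o(R)
\end{equation}
as $R\to\infty$, uniformly over $|x|\le R$, $|\sigma|\le R$ with $x\cdot e\ge\sigma$.
\end{itemize}
\end{lemma}
{\bf Proof.} Fix $e$ and $b$. By (\ref{shift}) and Lemma \ref{mS}, the two limits in (i) are measurable, translation invariant, and lie in $[c_0,L]$. So they are almost surely constants $\rho_b^\pm$.

Let $\eta>0$. For large $N$ the event
\[
A=\{(\rho_b^--\eta)s-N\le m_{e,0}(sb)\le(\rho_b^++\eta)s+N\ \hbox{ for all }s\ge0\}
\]
has positive probability. By the ergodic theorem, almost surely every point of $B_R$ lies within $o(R)$ of a point $z$ with $\tau_z\omega\in A$. Given $x$ and $\sigma$, put $s=x\cdot e-\sigma$ and choose such a $z$ within $o(R)$ of $x-sb$. Then
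\[
m_{e,\sigma}(x,\omega)=m_{e,0}(sb,\tau_z\omega)+o(R).
\]
Letting $\eta\to0$ we obtain (\ref{unif}) with the constants $\rho_b^\pm$, almost surely. Apply this with $\sigma=0$ and $x=sb'$, where $b'\cdot e=1$, and then exchange $b$ and $b'$. It follows that $\rho_b^\pm$ do not depend on $b$.

It remains to vary $e$. Let $\eta<1/2$, take $\Lambda$ from Lemma \ref{dod}, and suppose that $|e-e'|\le\eta/\Lambda$ and $r\ge2\Lambda$. Put $m=m_{e,z\cdot e-r}$ and $m'=m_{e',z\cdot e'-r}$. The set $O(z,e,(1-\eta)r,\Lambda)$ is disjoint from the closures of both source half-planes. On its base, $m$ and $m'$ are at most $L(1+2\eta r)$. Lemma \ref{dod}, used in both orders, gives
\[
|m(z)-m'(z)|\le L+(2L+1)\eta r
\]
for every $z$ and every $\omega$. Hence $\rho^\pm$ are continuous. Moreover, if (\ref{unif}) holds for a countable dense set of directions, then it holds for all of them. The set of $\omega$ for which it holds is translation invariant by (\ref{shift}). $\Box$

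\medskip
Define the slow and the fast Hamiltonians by
\[
H^\pm(p)=\frac{|p|}{\rho^\pm(p/|p|)},\qquad H^\pm(0)=0 .
\]
Note that $H^+\le H^-$. We also introduce the closed sets
\[
Q^+=\{H^+\le1\},\qquad Q^-=\{H^-\ge1\}.
\]
As usual, $D^+$ and $D^-$ denote the superdifferential and the subdifferential.

\begin{lemma}\label{limit}
Let $\omega\in\Omega_0$ and $R_n\to\infty$. Let $v_n$ be coarsely Lipschitz, and suppose that $v_n(R_nx)/R_n\to\bar v(x)$ locally uniformly. Let $U$ be open and $x_0\in U$. If the $v_n$ are subsolutions in $R_nU$, then $D^+\bar v(x_0)\subset Q^+$. If they are supersolutions in $R_nU$, then $D^-\bar v(x_0)\subset Q^-$.
\end{lemma}
{\bf Proof.} We may assume that $\bar v(x_0)=0$. Write the vector in question as $p=|p|e$. Fix $\eta$, and take $\Lambda$ from Lemma \ref{dod}. For a small $s>0$ put
\[
z=R_nx_0,\qquad r=sR_n,\qquad O=O(z,e,r,\Lambda),\qquad m=m_{e,z\cdot e-r}.
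\]

Suppose that $p\in D^+\bar v(x_0)$. If $s$ is small and then $n$ is large, $v_n\le-|p|r+\eta r$ on the base of $O$. Apply Lemma \ref{dod} to $v_n+(|p|-\eta)r$ and $m_*$, and use (\ref{unif}). We get
\[
(|p|-\eta)r\le(\rho^+(e)+\eta)r+o(R_n).
\]

Suppose that $p\in D^-\bar v(x_0)$. In the same way $v_n\ge-|p|r-\eta r$ in $\bar O$. Apply Lemma \ref{dod} to $m-L$ and $v_n+(|p|+\eta)r$. We get
\[
\rho^-(e)r\le(|p|+2\eta)r+o(R_n).
\]
In both cases we let $n\to\infty$ and then $\eta\to0$. $\Box$

\section{Existence of the burning velocity}\label{exist}

This section is devoted to the following statement.

\begin{thm}\label{equal}
We have $\rho^+=\rho^-$.
\end{thm}

The plan is as follows. We first prove equality wherever $Q^+$ or $Q^-$ is locally strictly convex. We then show that in two dimensions this is enough. The role of extreme points of convex hulls in nonconvex homogenization was noticed by Cardaliaguet and Souganidis \cite{CS17}. Here we need a local version, for both signs. The second step is in the spirit of the one-dimensional results \cite{ATY,KY}.

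Fix a sign $\pm$ and a direction $e$, and put $q=\rho^\pm(e)e$. For $\alpha>0$ let
\[
{\cal C}_\alpha=\{\xi:\ |\xi|\le\alpha,\ q\pm\xi\in Q^\pm\}.
\]
We say that $e$ is {\it exposed} for this sign if there are a vector $b$ with $b\cdot e=1$ and a number $\alpha_0\in(0,c_0)$ such that
\begin{equation}\label{exposed}
\xi\cdot b<0\qquad\hbox{for all }\xi\in{\cal C}_{\alpha_0}\setminus\{0\}.
\end{equation}

\begin{lemma}\label{key}
If $e$ is exposed for one of the signs, then $\rho^+(e)=\rho^-(e)$.
\end{lemma}
{\bf Proof.} Write $\rho=\rho^\pm(e)$ and fix $\alpha\in(0,\alpha_0)$. In this proof $C$ may depend on $b$.

{\it Step 1. A subadditive quantity.} For integers $\sigma$ put
\[
\Pi_\sigma=\{x\cdot e\ge\sigma\},\qquad h_\sigma(x)=\pm\big(m_{e,\sigma}(x)-\rho\,(x\cdot e-\sigma)\big).
\]
If $\omega\in\Omega_0$, then (\ref{unif}) shows that $h_\sigma(x)\le o(|x|)$ as $x\to\infty$ in $\Pi_\sigma$. Let ${\cal L}=\Z b+\Z e^\perp$. For integers $\sigma\le j\le k$ we may therefore define
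\[
f_\sigma(j)=\max_{x\in{\cal L}\cap\Pi_\sigma}\big[h_\sigma(x)-\alpha|x-jb|\big],\qquad
Y(j,k)=\sup_{\sigma\le j}\big[f_\sigma(k)-f_\sigma(j)\big].
\]
These are measurable, and for $j\le k\le l$
\[
|Y(j,k)|\le\alpha|b|(k-j),\qquad Y(j,l)\le Y(j,k)+Y(k,l).
\]
By (\ref{shift}), $Y(j,k)\circ\tau_b=Y(j+1,k+1)$. Kingman's subadditive ergodic theorem \cite{Kin} implies that $Y(0,k)/k$ converges almost surely. Now $Y(0,k)\ge h_0(kb)-f_0(0)$, and $\limsup h_0(kb)/k=0$ almost surely by Lemma \ref{rho}(i). So the limit is nonnegative. The gain is that a bound known along a subsequence now holds along the full sequence.

Fix $\omega\in\Omega_0$ for which this and Lemma \ref{rho}(i) hold. Choose $\sigma_k\le0$ with $f_{\sigma_k}(k)-f_{\sigma_k}(0)\ge-o(k)$. Let $x_k$ attain the maximum in $f_{\sigma_k}(k)$, and put $\phi_k=h_{\sigma_k}-f_{\sigma_k}(0)$. Then
\begin{equation}\label{two}
\alpha|x_k-kb|-o(k)\le\phi_k(x_k)\le\alpha|x_k|,\qquad \phi_k(x)\le\alpha|x|+C\quad\hbox{in }\Pi_{\sigma_k}.
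\end{equation}
The function
\[
v_k=q\cdot x\pm\phi_k
\]
differs from $m_{e,\sigma_k}$ by a constant.

{\it Step 2. We claim that $|x_k-kb|=o(k)$.} Suppose not, and put $R_k=|x_k-kb|$. Along a subsequence we have
\[
\frac{k}{R_k}\to s\in[0,\infty),\qquad \frac{x_k}{R_k}\to\bar x,\qquad \frac{\sigma_k}{R_k}\to\bar\sigma\in[-\infty,0].
\]
By (\ref{two}), we may also assume that $\phi_k(R_kx)/R_k$ converges locally uniformly to a Lipschitz function $\bar\phi$. Let $\Pi=\{x\cdot e\ge\bar\sigma\}$. It contains $0$ and $\bar x$, and
\[
|\bar x-sb|=1,\qquad \bar\phi(\bar x)\ge\alpha,\qquad \bar\phi(x)\le\alpha|x|\quad\hbox{in }\Pi .
\]
If $\bar\sigma$ is finite, then $\bar\phi$ is constant on $\partial\Pi$, by (\ref{growth}). Lemma \ref{limit}, applied to $v_k$ or to $(v_k)_*$, shows that $q\pm\xi\in Q^\pm$ whenever $\xi\in D^+\bar\phi(x)$ at an interior point $x$ of $\Pi$.

For $\alpha'\in(\alpha,\alpha_0)$ define an $\alpha'$-Lipschitz function on $\Pi$ by
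\[
f(z)=\max_{x\in\Pi}\big[\bar\phi(x)-\alpha'|x-z|\big].
\]
We have $f\ge\bar\phi$ and $f(0)\le0$. Let $f$ be differentiable at an interior point $z$, and let $x$ be a maximizer.

If $x$ is interior, then $f(z+y)-f(z)\ge\bar\phi(x+y)-\bar\phi(x)$ for small $y$. So $\nabla f(z)\in D^+\bar\phi(x)$, and hence $\nabla f(z)\in{\cal C}_{\alpha'}$. If $x\in\partial\Pi$, then $x$ is the orthogonal projection of $z$, because $\bar\phi$ is constant on $\partial\Pi$. In this case $\nabla f(z)=-\alpha'e$, which also belongs to ${\cal C}_{\alpha'}$.

Thus $\nabla f\in{\cal C}_{\alpha'}$ almost everywhere in the convex set $\Pi$. It follows that
\[
\alpha\le f(\bar x)-f(0)\le\max_{\xi\in{\cal C}_{\alpha'}}\xi\cdot\bar x .
\]
Letting $\alpha'\downarrow\alpha$, we find $\xi\in{\cal C}_\alpha$ such that
\[
\alpha\le\xi\cdot\bar x=s\,\xi\cdot b+\xi\cdot(\bar x-sb).
\]
The first term on the right is nonpositive by (\ref{exposed}), and the second is at most $\alpha$. Hence $\xi=\alpha(\bar x-sb)$ and $s\,\xi\cdot b=0$. Since $\xi\ne0$, (\ref{exposed}) gives $s=0$ and $\bar x\cdot b<0$.

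But $s=0$ means that $|x_k|/k\to\infty$ and $x_k/|x_k|\to\bar x$. Therefore
\[
|x_k-kb|-|x_k|=-k\,\bar x\cdot b+o(k).
\]
By (\ref{two}) the left side is at most $o(k)$. This contradicts $\bar x\cdot b<0$ and proves the claim.

{\it Step 3. Comparison with the front that starts at the origin.} Step 2, (\ref{two}) and the coarse Lipschitz bound give $\phi_k(kb)\ge-o(k)$. Fix $\eta$, take $\Lambda$ from Lemma \ref{dod}, and let $O=O(kb,e,k,\Lambda)$. This set lies in $\{x\cdot e>0\}$, and its base lies in $\{x\cdot e=0\}$. By (\ref{two}),
\[
\phi_k\le A_k:=\alpha(\Lambda+|b|)k+C\qquad\hbox{in }\bar O .
\]

For the sign $+$, we have $v_k\le A_k$ on the base and $v_k(kb)\ge\rho^+(e)k-o(k)$. Lemma \ref{dod}, applied to $v_k-A_k$ and $(m_{e,0})_*$, gives
\[
m_{e,0}(kb)\ge\rho^+(e)k-A_k-\eta k-o(k).
\]
For the sign $-$, we have $v_k\ge-A_k$ in $\bar O$ and $v_k(kb)\le\rho^-(e)k+o(k)$. Lemma \ref{dod}, applied to $m_{e,0}-L$ and $(v_k)_*+A_k+L$, gives
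\[
m_{e,0}(kb)\le\rho^-(e)k+A_k+\eta k+o(k).
\]
These bounds hold along the full sequence $k\to\infty$. In either case Lemma \ref{rho}(i) yields
\[
\rho^+(e)-\rho^-(e)\le\eta+\alpha(\Lambda+|b|).
\]
This is a deterministic inequality, and $\Lambda$ does not depend on $\alpha$. We let $\alpha\to0$ and then $\eta\to0$. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{equal}.} Suppose that the open set $\{\rho^+>\rho^-\}$ is not empty, and let $I$ be one of its components. By Lemma \ref{key}, no direction in $I$ is exposed. Let $e_1,e_2$ be the ends of an arc of length less than $\pi$ whose interior lies in $I$. Put $p_\lambda=(1-\lambda)e_1+\lambda e_2$. We claim that
\begin{equation}\label{chord}
J^\pm(\lambda):=\pm\big[H^\pm(p_\lambda)-(1-\lambda)H^\pm(e_1)-\lambda H^\pm(e_2)\big]\ge0,\qquad 0\le\lambda\le1 .
\end{equation}

Suppose that this fails for one of the signs. For small $\delta>0$, the function $J^\pm(\lambda)+\delta\lambda(1-\lambda)$ has a negative minimum at some $\lambda_0\in(0,1)$. Hence $J^\pm$ is touched from below at $\lambda_0$ by a strictly convex parabola, and it lies strictly above the tangent line of that parabola for $\lambda\ne\lambda_0$. Let $e=p_{\lambda_0}/|p_{\lambda_0}|$. By homogeneity there is a vector $b_0$ such that
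\[
\pm\big(H^\pm(p)-b_0\cdot p\big)\ge0
\]
in the sector spanned by $e_1$ and $e_2$, with equality exactly on the ray through $e$. In particular $b_0\cdot q=1$ for $q=\rho^\pm(e)e$.

Let $\xi\ne0$ be small, with $p=q\pm\xi\in Q^\pm$. If $p$ is not on the ray, then
\[
b_0\cdot\xi=\pm(b_0\cdot p-1)<\pm(H^\pm(p)-1)\le0 .
\]
If $p$ is on the ray, then $\xi$ is a negative multiple of $e$, and again $b_0\cdot\xi<0$. So $e\in I$ is exposed, with $b=b_0/(b_0\cdot e)$. This contradiction proves (\ref{chord}).

If the length of $I$ is at least $\pi$, let the length of the arc tend to $\pi$. Then $p_{1/2}\to0$, while (\ref{chord}) gives $H^+(p_{1/2})\ge1/L$. This is impossible. If the length of $I$ is less than $\pi$, take $e_1,e_2$ to be its ends. There $H^+=H^-$, so (\ref{chord}) gives $H^+(p_{1/2})\ge H^-(p_{1/2})$. This contradicts $\rho^+>\rho^-$ in $I$. $\Box$

\section{General initial data}\label{general}

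We set $\bar H=H^+=H^-$ and complete the proof of Theorem \ref{main}. The idea is to trap the level sets of both $G^\eps$ and $\bar G$ by means of one arrival time.

\medskip\noindent
{\bf Proof of Theorem \ref{main}.} Fix $\omega\in\Omega_0$. Let $|g|\le B$, and let $\mu$ be a modulus of continuity of $g$. Take $r>0$ and a number $\lambda$ for which $\{g<\lambda\}$ is not empty. Let $S$ be the open $r$-neighborhood of $\{g<\lambda\}$. Each component of $S$ contains a disc of radius $r$, so for small $\eps$ we may define
\[
m^\eps(x)=\eps\,m_{S/\eps}(x/\eps).
\]
By (\ref{growth}), for small $\eps$ we have $m^\eps<r$ in a neighborhood of $\bar S$. Moreover, $(m^\eps)_*(x)<2r$ implies $g(x)\le\lambda'$, where
\[
\lambda'=\lambda+\mu\big((2+2/c_0)r\big).
\]

Let $\theta_1$ and $\theta_2$ be continuous nondecreasing functions such that
\[
\begin{array}{ll}
\theta_1=\min(-B,\lambda)\ \hbox{ on }(-\infty,0],\qquad&\theta_1=\lambda\ \hbox{ on }[r,\infty),\\[1mm]
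\theta_2=\lambda'\ \hbox{ on }(-\infty,r],&\theta_2=\max(B,\lambda')\ \hbox{ on }[2r,\infty).
\end{array}
\]
By (V1), $\theta_1(m^\eps-t)$ is a subsolution of the equation for $G^\eps$. The function $\theta_2((m^\eps)_*-t)$ is a supersolution outside $\bar S$ and is constant near $\bar S$, so it is a supersolution everywhere. At $t=0$ these two functions lie below and above $g$ respectively. Therefore (V2) gives
\begin{equation}\label{trap}
m^\eps(x)\ge t+r\ \Rightarrow\ G^\eps(x,t)\ge\lambda,\qquad
m^\eps(x)\le t+r\ \Rightarrow\ G^\eps(x,t)\le\lambda' .
\end{equation}

Any sequence $\eps\to0$ has a subsequence along which $m^\eps$ converges locally uniformly to a Lipschitz function $\bar m$. By Lemma \ref{limit} and Theorem \ref{equal}, $\bar m$ is a viscosity subsolution of $\bar H(\nabla\bar m)=1$ in $\R^2$, and a supersolution outside $\bar S$. Also $c_0\dist(\cdot,S)\le\bar m\le L\,\dist(\cdot,S)$. The same barriers, now used for (\ref{eff}), show that (\ref{trap}) holds with $\bar m,\bar G$ in place of $m^\eps,G^\eps$.

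Let $(x^\eps,t^\eps)\to(x,t)$ along this subsequence. If $\bar G(x,t)<\lambda$, then $\bar m(x)<t+r$. So $m^\eps(x^\eps)<t^\eps+r$ for small $\eps$, and $G^\eps(x^\eps,t^\eps)\le\lambda'$. If $\bar G(x,t)>\lambda'$, then $\bar m(x)>t+r$, and in the same way $G^\eps(x^\eps,t^\eps)\ge\lambda$.

When $\{g<\lambda\}$ is empty, both $G^\eps$ and $\bar G$ are at least $\lambda$ everywhere. Since $\lambda$, $r$ and the original sequence are arbitrary, we conclude that $G^\eps\to\bar G$ locally uniformly. The statement about flat fronts follows from (V1), by taking $g=\arctan(p\cdot x)$ and $\eps=1/t$. $\Box$

\section{Examples of admissible flows}\label{examples}

Condition (\ref{flux}) clearly holds if $u$ is the sum of a flow with a bounded stream function and a constant wind of speed less than one. More generally, it holds if the averages of $u$ over all discs of some fixed radius $\ell$ have modulus at most $\gamma<1$. Indeed, the corresponding average of $\psi$ is $\gamma$-Lipschitz and differs from $\psi$ by at most $\ell\|u\|_\infty$. This is the kind of small mean drift assumed for $d=0$ in \cite{BIN}. It covers all uniformly almost periodic flows whose mean has modulus less than one.

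It is less obvious that (\ref{flux}) is automatic under the usual independence hypothesis.

\begin{prop}\label{finite}
Let $u$ be a stationary, Lipschitz, divergence-free planar field with $|u|\le M_0$. Suppose that its restrictions to any two sets at distance greater than $\ell$ are independent. Then almost surely
\[
|\psi(x)-\psi(y)|\le6M_0\ell+|\mathbb Eu|\,|x-y|\qquad\hbox{for all }x,y .
\]
\end{prop}
{\bf Proof.} Let $Z$ be the flux through the segment from $x$ to $y$. Let $Z_1$ and $Z_2$ be the fluxes through its two translates by $\ell$ in the normal directions. Incompressibility gives $|Z_i-Z|\le2M_0\ell$. The variables $Z_1$ and $Z_2$ are independent, so almost surely
\[
|Z_1-\mathbb EZ_2|=\big|\mathbb E[Z_1-Z_2\,|\,Z_1]\big|\le4M_0\ell .
\]
By stationarity, $|\mathbb EZ_2|\le|\mathbb Eu|\,|x-y|$. This proves the bound for fixed $x$ and $y$, and continuity extends it to all pairs at once. $\Box$

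\medskip
Theorem \ref{main} therefore applies to every medium of finite range that satisfies (\ref{coef}) and $|\mathbb Eu|<1$, whatever the amplitude of the flow.

There are ergodic mean zero flows for which (\ref{flux}) fails. An example is a strong shear made of independent layers, which contains arbitrarily wide bands of adverse wind. For such flows the constant in Theorem \ref{lower} depends on the location, and our proof of Lemma \ref{dod} does not apply. We leave that case open.

\begin{thebibliography}{99}
\bibitem{AC} S. Armstrong and P. Cardaliaguet, Stochastic homogenization of quasilinear Hamilton--Jacobi equations and geometric motions, J. Eur. Math. Soc. 20 (2018).
\bibitem{ATY} S. Armstrong, H. Tran and Y. Yu, Stochastic homogenization of nonconvex Hamilton--Jacobi equations in one space dimension, J. Differential Equations 261 (2016).
\bibitem{BIN} D. Burago, S. Ivanov and A. Novikov, Feeble fish in time-dependent waters and homogenization of the G-equation, Comm. Pure Appl. Math. 73 (2020).
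\bibitem{CM} L. Caffarelli and R. Monneau, Counter-example in three dimension and homogenization of geometric motions in two dimension, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{CNS} P. Cardaliaguet, J. Nolen and P. Souganidis, Homogenization and enhancement for the G-equation, Arch. Ration. Mech. Anal. 199 (2011).
\bibitem{CS13} P. Cardaliaguet and P. Souganidis, Homogenization and enhancement of the G-equation in random environments, Comm. Pure Appl. Math. 66 (2013).
\bibitem{CS17} P. Cardaliaguet and P. Souganidis, On the existence of correctors for the stochastic homogenization of viscous Hamilton--Jacobi equations, C. R. Math. Acad. Sci. Paris 355 (2017).
\bibitem{CKOR} P. Constantin, A. Kiselev, A. Oberman and L. Ryzhik, Bulk burning rate in passive-reactive diffusion, Arch. Ration. Mech. Anal. 154 (2000).
\bibitem{CIL} M. Crandall, H. Ishii and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992).
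\bibitem{EG} L. C. Evans and R. Gariepy, {\it Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{F} W. Feldman, Mean curvature flow with positive random forcing in 2-d, arXiv:1911.00488.
\bibitem{FS} W. Feldman and P. Souganidis, Homogenization and non-homogenization of certain non-convex Hamilton--Jacobi equations, J. Math. Pures Appl. 108 (2017).
\bibitem{FI} J. Fischer and J. Ingmanns, Quantitative homogenization of forced geometric motions through random fields of obstacles, arXiv:2603.12179.
\bibitem{GLXY} H. Gao, Z. Long, J. Xin and Y. Yu, Existence of an effective burning velocity in a cellular flow for the curvature G-equation proved using a game analysis, arXiv:2209.09228.
\bibitem{Giga} Y. Giga, {\it Surface Evolution Equations: A Level Set Approach}, Birkh\"auser, 2006.
\bibitem{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, Comparison principle and convexity preserving properties for singular degenerate parabolic equations on unbounded domains, Indiana Univ. Math. J. 40 (1991).
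\bibitem{Kin} J. F. C. Kingman, Subadditive ergodic theory, Ann. Probab. 1 (1973).
\bibitem{KRV} E. Kosygina, F. Rezakhanlou and S. R. S. Varadhan, Stochastic homogenization of Hamilton--Jacobi--Bellman equations, Comm. Pure Appl. Math. 59 (2006).
\bibitem{KY} E. Kosygina and A. Yilmaz, Homogenization of nonconvex viscous Hamilton--Jacobi equations in stationary ergodic media in one dimension, preprint, 2024.
\bibitem{LS} P.-L. Lions and P. Souganidis, Homogenization of degenerate second-order PDE in periodic and almost periodic environments and applications, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 22 (2005).
\bibitem{MMTXY} H. Mitake, C. Mooney, H. Tran, J. Xin and Y. Yu, Bifurcation of homogenization and nonhomogenization of the curvature G-equation with shear flows, arXiv:2303.16304.
\bibitem{NN} J. Nolen and A. Novikov, Homogenization of the G-equation with incompressible random drift in two dimensions, arXiv:1011.0016.
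\bibitem{Pet} N. Peters, {\it Turbulent Combustion}, Cambridge University Press, 2000.
\bibitem{XY} J. Xin and Y. Yu, Periodic homogenization of the inviscid G-equation for incompressible flows, Commun. Math. Sci. 8 (2010).
\bibitem{XYR} J. Xin, Y. Yu and P. Ronney, Lagrangian, game theoretic and PDE methods for averaging G-equations in turbulent combustion: existence and beyond, Bull. Amer. Math. Soc. 61 (2024).
\bibitem{Z} B. Ziliotto, Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample, Comm. Pure Appl. Math. 70 (2017).
\end{thebibliography}

\end{document}
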